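\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{introcorollary}{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
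\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\dq}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cone}{cone}

\begin{document}

\title{Hodge-Witt direct images and the slopes of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a variety over a perfect field has Witt-rational singularities if and only if the Frobenius slopes of its local rigid cohomology satisfy a simple bound. In particular, the vanishing theorem of Chatzistamatiou and R\"ulling extends from finite quotients to all $p$-adic homology manifolds. We prove their conjecture that Witt-rationality agrees with the notion of Blickle and Esnault, and for log resolutions we extend the criterion to the Hodge-Witt sheaves of higher degree. The main tool is a fibrewise vanishing criterion for Hodge-Witt direct images under an arbitrary proper morphism.
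\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

Let $k$ be a perfect field of characteristic $p>0$. Chatzistamatiou and R\"ulling proved that quotient singularities are invisible to Witt vector cohomology once bounded torsion is neglected \cite[Theorem 4.3.3]{CR}: if $S$ is a topological finite quotient and $f:X\to S$ is a quasi-resolution, then
\begin{equation*}\tag{1}\label{intro-eq}
Rf_*W\sO_{X,\Q}\cong W\sO_{S,\Q},\qquad Rf_*W\omega_{X,\Q}\cong W\omega_{S,\Q}.
\end{equation*}
They call an integral scheme \emph{Witt-rational} if it satisfies \eqref{intro-eq}, and \emph{$W\sO$-rational} if it satisfies the first half. Baudin's Grauert-Riemenschneider theorem for $W\omega$ \cite{Bau} has since shown that these two conditions agree. Further examples have come from birational geometry and from $F$-singularities, notably klt threefolds \cite{GNT,HW} and $F$-rational threefolds \cite{Bau}; see also \cite{BBP}.

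In this paper we determine exactly which schemes satisfy \eqref{intro-eq}. The answer is topological: it depends only on the local rigid cohomology of $S$ with its Frobenius. We also show that \eqref{intro-eq} is the first of a series of statements, one for each sheaf $W\Omega^j$.

\subsection{}
We write $H^n(Y)$ for the rigid cohomology of a $k$-scheme $Y$. A superscript such as $<r$ or $[j,j+1)$ denotes the part on which Frobenius has the indicated slopes. Our main tool relates the direct images of Illusie's sheaves $W\Omega^j_X$ to the slopes of the fibres. It requires neither smoothness nor flatness.

\begin{introthm}[cf.~Theorem \ref{thm-fibres}]\label{thm1}
Let $f:X\to S$ be a proper morphism of $k$-schemes, and let $i,j\ge0$.
\begin{enumerate}
\item If $H^{i+b}(X_s)^{<b+1}=0$ for all closed points $s\in S$ and all $0\le b\le j$, then $R^if_*W\Omega^j_{X,\Q}=0$.
\item We have $R^af_*W\Omega^b_{X,\Q}=0$ for all $a\ge i$ and $b\le j$ if and only if $H^{a+b}(X_s)^{[b,b+1)}=0$ for all such $a,b$ and all closed points $s\in S$.
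\end{enumerate}
\end{introthm}

The link between $W\sO$ and the slopes $<1$ over a point is the theorem of Berthelot, Bloch and Esnault \cite{BBE}. It was applied to isolated singularities in \cite[Section 4.6]{CR}.

\begin{introcorollary}[Corollary \ref{cor-dimension}]\label{cor1}
Let $f:X\to S$ be proper, and let $Z\subset S$ be the locus where the fibres have dimension $\ge i$. Then $R^if_*W\Omega^j_{X,\Q}=0$ for all $j>\dim f^{-1}(Z)$.
\end{introcorollary}

For $X$ smooth, $f$ birational and $j=\dim X$, this is Baudin's vanishing of $R^if_*W\omega_{X,\Q}$.

\subsection{}
Let $S$ be an integral quasi-projective scheme of dimension $d$. For a closed point $s$, let $H^n_s(S)$ be the rigid cohomology with support in $s$. For $m\ge0$ we consider the following condition.
\begin{itemize}
\item[$(\mathrm H_m)$] For every closed point $s$, the space $H^n_s(S)^{>d-m-1}$ is zero for $n\ne2d$, and has dimension $[k(s):k]$ for $n=2d$.
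\end{itemize}
Thus $S$ is required to look like a manifold in the highest slopes. If this holds without restriction on the slopes, we call $S$ a \emph{$p$-adic homology manifold}.

Blickle and Esnault \cite{BE} had earlier introduced a weaker notion of Witt-rationality. It asks that $W\sO_S\otimes\Q\to Rg_*W\sO_Y\otimes\Q$ split in the derived category of abelian sheaves, for a generically \'etale alteration $g:Y\to S$ with $Y$ smooth. Following \cite{CR} we call this \emph{BE-Witt-rationality}.

\begin{introthm}[Theorem \ref{thm-main}]\label{thm2}
The following conditions are equivalent.
\begin{enumerate}
\item $S$ has Witt-rational singularities.
\item $S$ has BE-Witt-rational singularities.
\item $S$ satisfies $(\mathrm H_0)$.
\end{enumerate}
In particular, \eqref{intro-eq} holds for every quasi-resolution of a $p$-adic homology manifold.
\end{introthm}

Topological finite quotients are $p$-adic homology manifolds, so this contains the theorem of Chatzistamatiou and R\"ulling. The equivalence of (1) and (2) was conjectured in \cite{CR}. It is the analogue of Kov\'acs' criterion for rational singularities \cite{Kov}; a $\Q_p$-version is proved in \cite{Bau}. Theorem \ref{thm2} does not use resolution of singularities.

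\subsection{}
The conditions $(\mathrm H_m)$ with $m>0$ govern the higher Hodge-Witt sheaves.

\begin{introthm}[Theorem \ref{thm-log}]\label{thm3}
Let $f:X\to S$ be a projective birational morphism with $X$ smooth. Suppose that $f$ is an isomorphism outside a closed subset $Z\subset S$, and that $E=f^{-1}(Z)_{\rm red}$ is a strict normal crossing divisor. Let $0\le m<\codim Z$. Then $S$ satisfies $(\mathrm H_m)$ if and only if
\[
W\Omega^j_{S,\Q}\xrightarrow{\ \simeq\ }Rf_*W\Omega^j_X(\log E)_\Q\qquad\text{for all }j\le m.
\]
For a $p$-adic homology manifold this holds for all $j<\codim Z$.
\end{introthm}

The bound $j<\codim Z$ is sharp already for smooth $S$ (Remark \ref{rem-sharp}). The statement is modelled on the higher rational singularities of Friedman and Laza \cite{FL}, and on their relation to rational homology manifolds in characteristic zero \cite{PP,DOR}. It is the only result of this paper in which a resolution is part of the data.

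\subsection{}
Witt-rationality was introduced in \cite{BE} to obtain congruences for rational points. For Cohen-Macaulay schemes the congruences turn out to characterize it.

\begin{introthm}[Theorem \ref{thm-points}, Corollary \ref{cor-ell}]\label{thm4}
Let $k$ be finite, let $S$ be Cohen-Macaulay, and let $f:X\to S$ be a quasi-resolution. Then $S$ is Witt-rational if and only if
\[
|X_s(\F_q)|\equiv1\mod q\qquad\text{for all }\F_q\supset k\text{ and all }s\in S(\F_q).
\]
This holds if $S$ is a $\Q_\ell$-homology manifold for one prime $\ell\ne p$.
\end{introthm}

For instance, for every non-constant polynomial $g$ over a finite field, the hypersurface $z^N=g(x_1,\dots,x_d)$ is Witt-rational as soon as $N$ is prime to a certain integer depending on $g$ (Example \ref{ex-cyclic}). We do not know whether the last assertion of Theorem \ref{thm4} holds without the Cohen-Macaulay hypothesis.

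\subsection{}
The paper is organized as follows. In Section 1 we recover the truncated complex $W\Omega^{<r}$, up to bounded torsion, as the cone of $p^r-T\varphi$ acting on power series with coefficients in the crystalline complex. This is a variant of the slope argument of Bloch and Illusie which needs no properness.

Section 2 contains the key step. Bounded torsion can be detected modulo a single power of $p$, and at that level Frobenius has coherent image. We deduce that vanishing over an open subset of the base implies vanishing of the cohomology relative to its complement. This gives $h$-descent, and it reduces Theorem \ref{thm1} to smooth families, which are treated in Section 3.

In Section 4 we compare the fibres of a quasi-resolution with local cohomology and prove Theorems \ref{thm2} and \ref{thm3}. Section 5 deals with finite fields.

\subsection{Notation and general conventions}
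We put $W=W(k)$ and $K_0=W[1/p]$. All $k$-schemes are separated and of finite type. Derived categories are regarded as $\infty$-categories, so that cones are functorial. For a complex $K$ we write $K/p^N$ for the cone of $p^N$. We denote by $W\Omega^{<r}$ the quotient complex $W\sO\to\dots\to W\Omega^{r-1}$.

A group or a sheaf is \emph{negligible} if it is killed by a non-zero integer. As in \cite[Section 3.7]{CR}, a subscript $\Q$ denotes the image in the quotient by negligible objects; this is finer than $\otimes\,\Q$. A complex is negligible if each of its cohomology objects is, and a map with negligible cone is an \emph{isogeny}. A family is \emph{uniformly} negligible if, in each degree, one integer works for all its members.

Our schemes have finite cohomological dimension. Hence a complex of Zariski sheaves is negligible if and only if its complexes of derived sections over the members of a basis are uniformly negligible. In particular $Rf_*$ preserves isogenies.

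\addtocontents{toc}{\protect\setcounter{tocdepth}{2}}

\section{Slope truncation of crystalline cohomology}

Throughout, $r\ge1$ is an integer.

\subsection{The functor $\Phi_r$}

\begin{definition}
Let $H$ be an abelian group with an endomorphism $\varphi$. We denote by $\kappa_r(H)$ and $\gamma_r(H)$ the kernel and the cokernel of $p^r-T\varphi$ on $H[[T]]=\prod_{n\ge0}HT^n$. For a complex $K$ with an endomorphism $\varphi$ we set
\[
\Phi_rK=\cone\bigl(p^r-T\varphi:K[[T]]\to K[[T]]\bigr).
\]
\end{definition}

There are exact sequences
\begin{equation}\label{eq-Phi}
0\to\gamma_r(H^nK)\to H^n(\Phi_rK)\to\kappa_r(H^{n+1}K)\to0.
\end{equation}
In particular $\Phi_r$ preserves isogenies. If $\varphi^e=0$, then $\kappa_r(H)$ and $\gamma_r(H)$ are killed by $p^{re}=p^{re}-(T\varphi)^e$. If $\varphi=p^r\theta$, they are killed by $p^r$, because $1-T\theta$ is invertible.

\begin{lemma}\label{lem-eval}
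Let $H$ be complete and separated for a descending filtration. Let $\varphi,\psi$ be filtered endomorphisms with $\varphi\psi=\psi\varphi=p^r$ and $\psi^n(H)\subset\mathrm{Fil}^nH$. Then
\[
\epsilon:\sum x_nT^n\mapsto\sum\psi^n(x_n)
\]
induces a surjection $\gamma_r(H)\to H$. Its kernel and $\kappa_r(H)$ are killed by $p^r$.
\end{lemma}

\begin{proof}
We claim that $0\to H[[T]]\xrightarrow{\psi-T}H[[T]]\xrightarrow{\epsilon}H\to0$ is exact. An element killed by $\psi-T$ satisfies $x_n=\psi(x_{n+1})$ for all $n$, so it is zero. If $\epsilon(\sum y_nT^n)=0$, then $x_n=-\sum_{i\ge0}\psi^i(y_{n+1+i})$ defines a preimage. Now $p^r-T\varphi=(\psi-T)\varphi$, and the kernel and cokernel of $\varphi$ are killed by $p^r$.
\end{proof}

\subsubsection{}\label{psi}
The absolute Frobenius acts on $W\Omega^a_R$ as $\varphi=p^aF$. Since $Vd=pdV$, the maps $\psi=p^{r-1-a}V$ define an endomorphism of the complex $W\Omega^{<r}_R$. Lemma \ref{lem-eval} applies to each term. On the subcomplex $W\Omega^{\ge r}_R$, the map $\varphi$ is divisible by $p^r$. Hence $\epsilon$ defines natural maps
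\[
\Phi_rW\Omega^\bullet_R\to W\Omega^{<r}_R,
\]
which are isogenies uniformly in $R$. The same holds with logarithmic poles.

\subsection{$F$-crystals}
Part (3) of the next lemma is a form of Katz's slope estimate \cite[Section 1.5]{Ka}.

\begin{lemma}\label{lem-crystal}
Let $L$ be a perfect field, and let $M$ be a free $W(L)$-module of finite rank $\mu$ with an injective semilinear endomorphism $\varphi$.
\begin{enumerate}
\item The inclusion of the constants identifies $\gamma_r(M)\otimes\Q$ with the quotient $(M\otimes\Q)^{<r}$ of $M\otimes\Q$.
\item The groups $\kappa_r(M/p^N)$, $N\ge1$, are uniformly negligible.
\item If all slopes are $\ge r$, then $p^{r\mu}\varphi^n$ is divisible by $p^{r(n+1)}$ for all $n\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the slope decomposition, $M$ is isogenous to $M_1\oplus M_2$, where $\varphi$ is divisible by $p^r$ on $M_1$, and $\psi=p^r\varphi^{-1}$ is integral and topologically nilpotent on $M_2$. Applying Lemma \ref{lem-eval} to $M_2$ and $M_2/p^N$ gives (1) and (2).

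In (3), put $\theta=p^{-r}\varphi$. Then $M'=\sum_n\theta^nM$ is a lattice. The images of $M+\dots+\theta^nM$ in $M'/pM'$ increase strictly until they fill this space. By Nakayama's lemma, $M'=\sum_{n<\mu}\theta^nM\subset p^{-r(\mu-1)}M$.
\end{proof}

\subsection{Derived crystalline cohomology}

\subsubsection{}\label{derived}
Let $C$ be derived crystalline cohomology. It is the $p$-completed left Kan extension of $R\mapsto W\Omega^\bullet_R$ from polynomial algebras to animated $k$-algebras, and it carries a Frobenius $\varphi$. We use the following standard properties; see \cite{Bh} and \cite[Section 8.2]{BMS}.
\begin{enumerate}
\item For $R$ smooth, $C(R)=W\Omega^\bullet_R$.
\item The complex $C(R)/p$ has an exhaustive increasing (conjugate) filtration with graded pieces $\bigwedge^aL_{R/k}[-a]$. Hence $C$ satisfies Nisnevich descent and extends to schemes.
\item $C(R_1\otimes^L_RR_2)=C(R_1)\,\hat\otimes^L_{C(R)}\,C(R_2)$.
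\end{enumerate}

We write $LW\Omega^j$, $LW_n\Omega^j$ and $LW\Omega^{<r}$ for the left Kan extensions of $W\Omega^j$, $W_n\Omega^j$ and $W\Omega^{<r}$. We evaluate them only on algebras $R$ of finite type and on the Koszul quotients $R\dq g=R\otimes^L_{k[t]}k$, where $t\mapsto g$. These have simplicial resolutions by finitely generated polynomial algebras, so $LW\Omega^j=R\varprojlim LW_n\Omega^j$ on them.

For $R$ of finite type, $H^0(LW_n\Omega^j(R))=W_n\Omega^j_R$ by the universal property of the de Rham-Witt complex. For $R$ smooth there is no other cohomology, since on smooth algebras $W_n\Omega^j$ is obtained from the $\Omega^a$ through finitely many natural short exact sequences \cite[I, Corollaire 3.9]{Il}.

\begin{proposition}\label{prop-derived}
\begin{enumerate}
\item There are natural maps $\Phi_rC(R)\to LW\Omega^{<r}(R)$, which are isogenies uniformly in $R$.
\item The maps $\Phi_rC(R\dq g)\to\Phi_rC(R/g)$ are isogenies, uniformly in $R$ and $g$.
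\item If $R\to R'$ induces a finite universal homeomorphism, then the maps $\Phi_rC(R_h)\to\Phi_rC(R'_h)$ are isogenies, uniformly in $h\in R$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On the fibre of $C(R)\to LW\Omega^{<r}(R)$, the map $\varphi$ is divisible by $p^r$. For a resolution $P_\bullet\to R$, the double complex $W\Omega^{<r}_{P_\bullet}$ has finitely many terms on each diagonal. So Lemma \ref{lem-eval} applies to the terms of its total complex.

By \ref{psi}, the kernel and cokernel of $\varphi$ on the cohomology of $LW\Omega^{<r}$ are killed by $p^r$. For (2) and (3) it therefore suffices to find a ring map in the opposite direction such that both composites are a fixed power of Frobenius. In case (3) this is \cite[Proposition 6.6]{Ko}.

In case (2), the map $\pi:R\dq g\to R/g$ is a square-zero extension of animated rings. The Frobenius $\mathrm{Fr}$ induces zero on cotangent complexes. Hence there is no obstruction to finding $u:R/g\to R\dq g$ with $\pi u=\mathrm{Fr}$. The maps $u\pi$ and $\mathrm{Fr}$ differ by a derivation, which vanishes after composition with $\mathrm{Fr}$. Thus both composites of $\pi$ and $u\circ\mathrm{Fr}$ are $\mathrm{Fr}^2$.
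\end{proof}

\section{Excision and descent}

\subsection{Frobenius modules of finite level}

\begin{lemma}\label{lem-module}
Let $\Lambda$ be a noetherian $\Z/p^N$-algebra with a lift $\varphi$ of Frobenius, and let $\tau\in\Lambda$ satisfy $\varphi(\tau)=\tau^p$. Let $H$ be a $\Lambda$-module with a semilinear endomorphism $\varphi$ whose image lies in a finitely generated submodule $H_0$. Put $\varphi_M=\tau^{(p-1)M}\varphi$. For all sufficiently large $M$, the following hold for every $\lambda\in\Lambda$.
\begin{enumerate}
\item If $p^e$ kills $\kappa_r(H[1/\tau\lambda],\varphi)$, then $p^{e+r}$ kills $\kappa_r(H[1/\lambda],\varphi_M)$.
\item If $p^e$ kills $\gamma_r(H[1/\tau],\varphi)$, then $p^{e+2r}$ kills $\gamma_r(H[1/\lambda],\varphi_M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $\tau$-power torsion of $H_0$ is bounded. So for large $M$ and all $\lambda$, the map $\varphi_M$ kills the $\tau$-power torsion of $H[1/\lambda]$. Let $x=\sum x_nT^n$ be killed by $p^r-T\varphi_M$. Then $\tau^Mx$ is killed by $p^r-T\varphi$, so every $p^ex_n$ is $\tau$-power torsion. It follows that $p^{e+r}x_n=\varphi_M(p^ex_{n-1})=0$, where $x_{-1}=0$.

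(2) Let $H'$ be the set of $x_0\in H[1/\tau]$ which extend to an infinite sequence satisfying $p^rx_n=\varphi(x_{n-1})$ for $n\ge1$. It is a $\Lambda[1/\tau]$-submodule, and $\varphi(H')\subset p^rH'$. The hypothesis, applied to constant power series, gives $p^eH[1/\tau]\subset p^rH'$. Therefore $H''=p^rH'\cap H_0[1/\tau]$ contains both $p^eH_0[1/\tau]$ and $\varphi(H')$. In particular $\varphi(H'')\subset p^rH''$.

Let $H_1$ be the preimage of $H''$ in $H_0$. It is finitely generated, it contains $p^eH_0$, and $H_1[1/\tau]=H''$. Checking on generators, we find $\varphi_M(H_1)\subset p^rH_1$ for large $M$. Hence the module $H_2=(p^{e+r}H+H_1)[1/\lambda]$ satisfies $\varphi_M(H_2)\subset p^rH_2$. Given $y_n\in H_2$, we can now solve
\[
p^rx_n=p^ry_n+\varphi_M(x_{n-1})
\]
recursively in $H_2$. Thus the image of $p^r-T\varphi_M$ contains $p^rH_2[[T]]$.
\end{proof}

\subsection{Excision}

\subsubsection{}\label{complexes}
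Let $S$ be a $k$-scheme. By a \emph{complex of proper $S$-schemes} we mean a bounded complex $\sX$ of presheaves on $S$-schemes whose terms are finite sums of presheaves $\Z[Y]$, with $Y$ proper over $S$. For a presheaf of complexes $E$ we put $E(\sX)=R\mathrm{Hom}(\sX,E)$. We write $\sX_V$ for the base change along $V\to S$.

A commutative cube of proper $S$-schemes has such a total complex. For a morphism $Y'\to Y$, for example, $E(\sX)$ is the fibre of $E(Y)\to E(Y')$.

We denote by $\sF_r(\sX)$ the complex of sheaves $V\mapsto\Phi_rC(\sX_V)$ on $S$. For an affine open $U\subset S$ and $n\in\Z$ we consider the following condition.
\begin{itemize}
\item[$(*_n)$] The groups $H^n(\Phi_rC(\sX_V)/p^N)$, for $N\ge1$ and $V\subset U$ a principal open subset, are uniformly negligible.
\end{itemize}
It holds for all $n$ if $\sF_r(\sX)|_U$ is negligible.

\begin{thm}\label{thm-excision}
Let $S$ be affine, $g\in\sO(S)$ and $Z=V(g)$. If $\sX$ satisfies $(*_n)$ over $S\setminus Z$, then the $n$-th cohomology sheaf of the fibre of $\sF_r(\sX)\to\sF_r(\sX_Z)$ is negligible.
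\end{thm}

\begin{proof}
Let $p^e$ kill the groups in $(*_n)$, and fix $N=2e+3r+1$. Choose a surjection $P=k[t,x_1,\dots,x_\nu]\to\sO(S)$ with $t\mapsto g$. For $h\in P$ we write $\sX_h$ for the base change to $\{h\ne0\}$. Put
\[
\Lambda=W_N(k)[\tau,\xi_1,\dots,\xi_\nu],\qquad \tau=[t]^{p^N},\quad \xi_i=[x_i]^{p^N}.
\]
These elements are closed in $W\Omega^\bullet_P/p^N$. Hence $C/p^N$ takes values in $D(\Lambda)$ on $P$-schemes, and $\varphi$ is semilinear.

\emph{Step 1: localization.} Let $\lambda_h\in\Lambda$ lift $h^{p^N}$. For a proper $S$-scheme $Y$ we have
\[
H^i(C(Y_h)/p^N)=H^i(C(Y)/p^N)[1/\lambda_h].
\]
Indeed, the $p$-adic and conjugate filtrations reduce this to the quasi-coherence of $\bigwedge^aL_{Y/k}$. The same holds for $Y\dq g$.

\emph{Step 2: finiteness.} On polynomial algebras, consider the Nygaard ideals
\[
\mathcal N^a=\bigl(p^{a-1}VW\sO\to\dots\to VW\Omega^{a-1}\to W\Omega^a\to\cdots\bigr).
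\]
We have $p^N\in\mathcal N^N$ and $\varphi(\mathcal N^N)\subset p^NW\Omega^\bullet$. Thus $\varphi$ modulo $p^N$ factors as
\[
W\Omega^\bullet/p^N\to W\Omega^\bullet/\mathcal N^N\to W\Omega^\bullet/p^N,
\]
where the first map is $\Lambda$-linear and the second is semilinear. By \cite[Lemma 8.2]{BMS}, $\varphi/p^a$ is a quasi-isomorphism from $\mathcal N^a/\mathcal N^{a+1}$ to the canonical truncation of $\Omega^\bullet$ in degrees $\le a$.

The left Kan extension of the middle term therefore has a finite filtration with graded pieces $\bigwedge^bL[-b]$, on which $\Lambda$ acts through the finite map $\Lambda\to P$. The complexes $\bigwedge^bL$ are pseudo-coherent. So on $Y$ and on $Y\dq g$ the cohomology groups of the middle term are finitely generated over $\Lambda$.

Let $K_1(h)$ be the fibre of $C(\sX_h)\to C(\sX_h\dq g)$, and set $H^i=H^i(K_1(1)/p^N)$. We have shown that $\varphi(H^i)$ lies in a finitely generated submodule. By Step 1,
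\[
H^i[1/\lambda_h]=H^i(K_1(h)/p^N),\qquad H^i[1/\tau\lambda_h]=H^i(C(\sX_{th})/p^N).
\]
By \eqref{eq-Phi}, $p^e$ kills $\gamma_r(H^n[1/\tau])$ and all the groups $\kappa_r(H^{n+1}[1/\tau\lambda_h])$.

\emph{Step 3: twisting.} Represent $C(k[t])$ by the de Rham complex $D$ of $W\langle t\rangle$, with $\varphi(t)=t^p$. For $m\ge1$ consider the differential ideal
\[
I_m=\bigl(t^mW\langle t\rangle\to t^mW\langle t\rangle\,dt/t\bigr),\qquad\text{and put}\qquad K_m(h)=C(\sX_h)\,\hat\otimes^L_D\,I_m.
\]
For $m=1$ this agrees with the previous notation, by \ref{derived}(3). Frobenius is nilpotent on $I_1/I_m$. Hence, for fixed $m$, the maps $\Phi_rK_m(h)\to\Phi_rK_1(h)$ are isogenies uniformly in $h$.

Take $m=1+Mp^N$. Multiplication by $t^{Mp^N}$ is an isomorphism of differential graded modules $I_1/p^N\to I_m/p^N$. Under it, the Frobenius of the target corresponds to $t^{(p-1)Mp^N}\varphi$. Consequently
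\[
\bigl(H^i(K_m(h)/p^N),\varphi\bigr)\cong\bigl(H^i[1/\lambda_h],\varphi_M\bigr).
\]
Fix a large $M$. By Lemma \ref{lem-module} and \eqref{eq-Phi}, the group $H^n(\Phi_rK_m(h)/p^N)$ is killed by $p^{N-1}$ for every $h$.

\emph{Step 4: conclusion.} Let $J=H^n(\Phi_rK_m(h))$. The quotient $J/p^NJ$ embeds in $H^n(\Phi_rK_m(h)/p^N)$, so $p^{N-1}J=p^NJ$. This group is $p$-divisible and derived $p$-complete, hence zero. Thus the groups $H^n(\Phi_rK_1(h))$ are uniformly negligible. By Proposition \ref{prop-derived}(2) we may replace $\sX\dq g$ by $\sX_Z$.
\end{proof}

\begin{corollary}\label{cor-generic}
Suppose that every integral closed subscheme $S'\subset S$ has a dense affine open subset over which $\sX_{S'}$ satisfies $(*_n)$. Then $\sH^n(\sF_r(\sX))$ is negligible.
\end{corollary}

\begin{proof}
We may assume that $S$ is affine, and reduced by Proposition \ref{prop-derived}(3). Choose $g\ne0$ such that $(*_n)$ holds over $\{g\ne0\}$. By noetherian induction the assertion holds for $V(g)$. Now apply Theorem \ref{thm-excision}.
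\end{proof}

\subsection{Descent}
We need $h$-descent in order to pass to smooth families. For $W\sO$ it is due to Bhatt and Scholze \cite[Section 11]{BS}, following \cite{BBE}. For Witt differentials on regular varieties, Ertl and Miller \cite{EM} prove it in cohomological degree zero, and in all degrees assuming resolution of singularities.

\begin{proposition}\label{prop-square}
Let $Y'\to Y$ be a proper morphism which is invariant under an action of a finite group $G$ on $Y'$. Let $Z\subset Y$ be closed, with preimage $Z'$. Suppose that over $Y\setminus Z$ each geometric fibre is a single $G$-orbit. Then
\[
\sF_r(Z\to Y)\to\sF_r(Z'\to Y')
\]
identifies the cohomology sheaves of the source with the $G$-invariants of those of the target, up to negligible sheaves on $Y$.
\end{proposition}

\begin{proof}
Let $\sX$ be the cone of $|G|-\sum_{\sigma\in G}\sigma$ acting on the total complex of the square formed by $Z',Y',Z,Y$. We have to show that $\sF_r(\sX)$ is negligible. By Corollary \ref{cor-generic} it suffices to do so over a dense open subset $V$ of each integral closed subscheme of $Y$.

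If $V\subset Z$, then $\sX_V$ is acyclic. Otherwise we may assume that $V$ is smooth and disjoint from $Z$, and that $Y'_V\to V$ factors equivariantly as a finite universal homeomorphism followed by a finite \'etale map. Then the claim follows from Proposition \ref{prop-derived} and \'etale descent for $W\Omega^j_V$.
\end{proof}

\subsubsection{}\label{sharp}
Let $S$ be affine. For a presheaf of complexes $E$ on $S$-schemes, put
\[
E^\sharp(Y)=\Bigl(\prod_{h\in\sO(S)}E(Y_h)^{\N}\Bigr)\otimes\Q.
\]
Then $H^nE^\sharp(Y)=0$ if and only if the groups $H^nE(Y_h)$ are uniformly negligible.

A presheaf of complexes of $\Q$-vector spaces satisfies descent for all $h$-hypercoverings if it satisfies Nisnevich descent and if, for all squares as in Proposition \ref{prop-square}, the square obtained by taking $G$-invariants is cartesian \cite[Section 3.3]{CD2}. Therefore $(\Phi_rC)^\sharp$ satisfies descent for $h$-hypercoverings.

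\begin{proposition}\label{prop-comparison}
For every $k$-scheme $Y$, the natural map $\sF_r(Y)\to W\Omega^{<r}_Y$ is an isogeny. Moreover $W\Omega^j_Y$ is negligible for $j>\dim Y$.
\end{proposition}

\begin{proof}
We may assume that $Y=S=\Spec R$. By Proposition \ref{prop-derived}(1), the presheaves $(LW\Omega^{<r})^\sharp$ satisfy descent for affine $h$-hypercoverings. Hence so do the $(LW\Omega^j)^\sharp$. On smooth algebras there are natural exact sequences \cite[II, Th\'eor\`eme 1.2]{IR}
\[
0\to W\Omega^{j-1}\xrightarrow{(F^n,-F^nd)}W\Omega^{j-1}\oplus W\Omega^j\xrightarrow{dV^n+V^n}W\Omega^j\to W_n\Omega^j\to0.
\]
Taking left Kan extensions and the product over $n$, we see that $(\prod_nLW_n\Omega^j)^\sharp$ satisfies descent as well.

By de Jong's theorem, $S$ has an $h$-hypercovering by smooth affine schemes. So this presheaf has no cohomology in negative degrees. In other words, $LW_n\Omega^j(R_h)\to W_n\Omega^j_{R_h}$ is an isogeny uniformly in $n$ and $h$. Passing to the derived limit proves the first assertion.

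The second is clear for smooth $Y$. It follows in general by induction on the dimension, applying Proposition \ref{prop-square} to Galois alterations of the components.
\end{proof}

From now on we identify $\sF_r(\sX)$, up to isogeny, with $Rf_*W\Omega^{<r}_\sX$, where $f$ stands for the structure maps to $S$.

\section{Hodge-Witt direct images}

\subsection{The generic situation}

\subsubsection{}\label{point}
Let $\sX$ be a cube of proper schemes over a perfect field. There is a simplicial cube $\sY_\bullet\to\sX$ of smooth projective schemes which is a proper hypercovering at each vertex (cf.~\cite[Section 6.2]{De}). Its rational crystalline cohomology is the rigid cohomology $H^*(\sX)$, compatibly with Frobenius \cite{Ts,Na}.

By descent and Lemma \ref{lem-crystal}(1) we obtain $H^n(\sX,W\Omega^{<r})\otimes\Q=H^n(\sX)^{<r}$, compatibly with the projections as $r$ varies. Hence
\begin{equation}\label{eq-point}
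H^i(\sX,W\Omega^j)\otimes\Q\cong H^{i+j}(\sX)^{[j,j+1)}.
\end{equation}
For $j=0$ this is the theorem of \cite{BBE}.

\begin{proposition}\label{prop-generic}
Let $S$ be integral, let $\sX$ be a cube of proper $S$-schemes, and let $n\in\Z$. There is a dense affine open $U\subset S$ with the following properties.
\begin{enumerate}
\item If $H^{n-a}(\sX_s)^{<r-a}=0$ for all closed points $s\in U$ and all $0\le a<r$, then $\sX$ satisfies $(*_n)$ over $U$.
\item For every principal open $V\subset U$ and every closed point $s\in V$, the map $H^n(\sX_V,W\sO)\otimes\Q\to H^n(\sX_s,W\sO)\otimes\Q$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a hypercovering as in \ref{point} over the perfect closure of $k(S)$, truncate it at a level much larger than $n$, and spread it out. Finite universal homeomorphisms of the base are harmless by Proposition \ref{prop-derived}(3). So we may assume that the truncated hypercovering is defined over an affine open $U$ which is \'etale over $\G_m^\delta$, and that its terms are smooth and projective over $U$. Let $\sY$ be its total complex. By \ref{sharp} we may replace $\sX$ by $\sY$ in all the degrees that matter.

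Let $A$ be the $p$-complete \'etale lift of $\sO(U)$ over the formal torus, with $\varphi(x_i)=x_i^p$. Then $\sE=R\Gamma_{\rm crys}(\sY/A)$ is a perfect complex with Frobenius, and its formation commutes with base change \cite[Section 7]{BO}. The local ring $A_{(p)}$ is a discrete valuation ring. After shrinking $U$, the quotient $E^b$ of $H^b(\sE)$ by its $p$-power torsion is therefore free for all $b$; the torsion is bounded. The fibre of $E^b\otimes\Q$ at the Teichm\"uller lift of a closed point $s$ is $H^b(\sY_s)$. We write $E^b_V$ for the base change to the lift $A_V$ of $V$.

Frobenius multiplies the forms $dx_i/x_i$ by $p$. Thus the filtration by the degree of forms on the base is a finite $\varphi$-stable filtration of $C(\sY_V)$ with graded pieces
\begin{equation}\label{eq-Leray}
(\sE_V,p^a\varphi)[-a]^{\oplus\binom\delta a},\qquad 0\le a\le\delta.
\end{equation}
The pieces with $a\ge r$ become uniformly negligible under $\Phi_r$. For $a<r$ we have $p^r-Tp^a\varphi=p^a(p^{r-a}-T\varphi)$. So for (1) it suffices to bound the exponents of
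\[
\kappa_{r-a}(E^{n-a+1}_V/p^N)\quad\text{and}\quad\gamma_{r-a}(E^{n-a}_V/p^N)
\]
independently of $V$ and $N$.

Let $L$ be the perfect closure of $k(U)$. The $\varphi$-equivariant map $A_V\to W(L)$ is injective modulo $p^N$. Hence Lemma \ref{lem-crystal}(2) bounds the first group.

For the second, put $\rho=r-a$, and let $\mu$ be the rank of $E^{n-a}$. By Lemma \ref{lem-crystal}(3), the matrix of $p^{\rho\mu}\varphi^i$ is divisible by $p^{\rho(i+1)}$ at every Teichm\"uller point. Since $U$ is reduced, it is divisible by $p^{\rho(i+1)}$ over $A$. Hence the operator
\[
p^{\rho\mu}(p^\rho-T\varphi)^{-1}=\sum_{i\ge0}p^{\rho(\mu-i-1)}T^i\varphi^i
\]
is integral on $E^{n-a}_V[[T]]$, and $p^{\rho\mu}$ kills the second group.

For (2), take $r=1$ in \eqref{eq-Leray}. Since $\kappa_1$ vanishes on torsion-free groups, the map in question is obtained by applying $\gamma_1(-)\otimes\Q$ to the surjection $E^n_V\to E^n\otimes_AW(k(s))$.
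\end{proof}

\subsection{The fibrewise criterion}

\begin{thm}\label{thm-fibres}
Let $S$ be a $k$-scheme, let $\sX$ be a cube of proper $S$-schemes, and let $i\in\Z$ and $j\ge0$.
\begin{enumerate}
\item If $H^{i+b}(\sX_s)^{<b+1}=0$ for all closed points $s$ and all $0\le b\le j$, then $R^if_*W\Omega^j_\sX$ is negligible.
\item The sheaves $R^af_*W\Omega^b_\sX$ are negligible for all $a\ge i$ and $b\le j$ if and only if $H^{a+b}(\sX_s)^{[b,b+1)}=0$ for all such $a,b$ and all closed points $s$.
\end{enumerate}
In particular, $Rf_*W\Omega^b_\sX$ is negligible for all $b\le j$ if and only if $H^*(\sX_s)^{<j+1}=0$ for all closed points $s$.
\end{thm}

\begin{proof}
(1) By Proposition \ref{prop-generic}(1) and Corollary \ref{cor-generic}, the outer terms of the exact sequence
\[
R^{i+j-1}f_*W\Omega^{<j}_\sX\to R^if_*W\Omega^j_\sX\to R^{i+j}f_*W\Omega^{<j+1}_\sX
\]
are negligible.

(2) The condition on the fibres implies the hypothesis of (1) for every pair $(a,b)$ with $a\ge i$ and $b\le j$. This gives one direction.

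Conversely, suppose that $H^{a+b}(\sX_s)^{[b,b+1)}\ne0$ for some $s$, some $a\ge i$ and some $b\le j$. Choose these with $a$ maximal. The cube $\sX_s\to\sX$ has acyclic fibre at $s$, and the same fibres as $\sX$ elsewhere. By the direction already proved, its sheaf $R^{a+1}f_*W\Omega^b$ is negligible. Hence $R^af_*W\Omega^b_\sX\to H^a(\sX_s,W\Omega^b)$ has negligible cokernel. The target is not negligible by \eqref{eq-point}, so neither is the source.
\end{proof}

\begin{corollary}\label{cor-dimension}
Let $f:X\to S$ be proper, and let $Z=\{s\in S\mid\dim X_s\ge i\}$. Then $R^if_*W\Omega^j_{X,\Q}\cong R^if_*W\Omega^j_{X_Z,\Q}$ for all $j$. This sheaf is zero for $j>\dim X_Z$.
\end{corollary}

\begin{proof}
For $s\notin Z$ and $a\ge i$ we have $H^a(X_s,W\Omega^b)=0$. Apply Theorem \ref{thm-fibres}(2) to the morphism $X_Z\to X$, and then use Proposition \ref{prop-comparison}.
\end{proof}

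\section{Witt-rational singularities}

In this section and the next, $S$ is integral and quasi-projective of dimension $d$.

\subsection{The slopes of local cohomology}

\subsubsection{}\label{quasi}
We recall some facts from \cite[Sections 4.2--4.4]{CR}. A \emph{quasi-resolution} $f:X\to S$ is a projective, surjective, generically finite and purely inseparable morphism whose source is an integral topological finite quotient. By de Jong's theorem there is one of the form $X=X'/G$, with $X'$ smooth and $G$ finite. Any two are dominated by a third. Witt-rationality and $W\sO$-rationality can be tested on a single quasi-resolution.

We put
\[
Q=\cone(W\sO_S\to Rf_*W\sO_X),
\]
and we write $\tilde H^*(X_s)$ for the cokernel of $H^*(s)\to H^*(X_s)$. The isocrystals $\tilde H^n(X_s)^{<1}$ do not depend on $f$. This follows from \cite[Theorem 4.3.3]{CR} and from Theorem \ref{thm-fibres}, applied to a morphism between two quasi-resolutions.

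The next proposition is a local form of a comparison in the top slopes used by Baudin \cite{Bau}.

\begin{proposition}\label{prop-local}
For every closed point $s\in S$ and every $n$,
\[
H^n(X_s)^{<1}\cong\bigl(H^{2d-n}_s(S)^{>d-1}\bigr)^\vee(-d).
\]
Hence $(\mathrm H_0)$ holds if and only if $\tilde H^*(X_s)^{<1}=0$ for all closed points $s$.
\end{proposition}

\begin{proof}
Take $X=X'/G$. Let $Z\subsetneq S$ be a closed subset outside which the geometric fibres of $X'\to S$ are $G$-orbits. Rigid cohomology satisfies $h$-descent \cite{Ts}, so there is an exact triangle
\begin{equation}\label{eq-triangle}
R\Gamma_s(S)\to R\Gamma_{X'_s}(X')^G\oplus R\Gamma_s(Z)\to R\Gamma_{X'_s}(X'_Z)^G.
\end{equation}

The cohomology of a scheme $Y$ has slopes in $[0,\dim Y]$. For smooth $Y$ this follows from \cite[Section 5.4]{Ke} and duality, and the general case follows by descent and induction. The same bound then holds for cohomology with supports. So the terms involving $Z$ have no slopes $>d-1$.

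Finally, $H^{2d-n}_{X'_s}(X')\cong H^n(X'_s)^\vee(-d)$ by Poincar\'e duality \cite{Ber}, and $H^n(X'_s)^G=H^n(X_s)$.
\end{proof}

\begin{remark}\label{rem-quotient}
Since $H^0(s)\subset H^0(X_s)$, the part of slope $d$ of $H^{2d}_s(S)$ has dimension at least $[k(s):k]$. So a $p$-adic homology manifold satisfies $(\mathrm H_m)$ for all $m$.

Suppose that $S$ is normal and that $Y\to S$ is finite and surjective, with $Y$ smooth and connected. By descent, $H^n_s(S)$ and $H^n_{Y_s}(Y)$ are the invariants of the cohomology of a normal closure under a group and a subgroup. Thus the first embeds in the second, and is concentrated in degree $2d$ and slope $d$. Proposition \ref{prop-local} and Zariski's connectedness theorem give its dimension. Hence topological finite quotients are $p$-adic homology manifolds.
\end{remark}

\subsection{Classes with support}

\begin{proposition}\label{prop-support}
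Suppose that $S$ does not satisfy $(\mathrm H_0)$. After replacing $S$ by a non-empty open subset, there are a quasi-resolution $f:X\to S$, an irreducible closed subset $Z$ of codimension $c\ge1$, and a closed point $z\in Z$ with the following properties.
\begin{enumerate}
\item $Q$ is negligible on $S\setminus Z$.
\item $\tilde H^*(X_z)^{<1}$ is non-zero and is concentrated in degrees $<c$.
\item If $H^i_{X_Z}(X,W\sO)\otimes\Q\to H^i(S,Q)\otimes\Q$ is surjective, then $\tilde H^i(X_z)^{<1}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the set of closed points $s$ with $\tilde H^*(X_s)^{<1}\ne0$, and let $Z$ be its closure. Then $Z\ne S$. We may assume that $S$ is affine and $Z$ is irreducible and non-empty. By Noether normalization there is a morphism $S\to T=\A^{d-c}$ which is finite and surjective on $Z$. We shall repeatedly replace $T$ by a principal open subset, and $S$ by its preimage. The set $B$ remains dense in $Z$.

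Let $\bar S\subset\P^N_T$ be a projective closure of $S\subset\A^N_T$. Since $Z$ is finite over $T$, it is closed in $\bar S$. Apply de Jong's theorem to the reduction of $\bar S$ over the perfect closure of $k(T)$, and spread out. We obtain a finite universal homeomorphism $T_1\to T$ with $T_1$ smooth, a smooth projective morphism $\bar X'\to T_1$, and a quasi-resolution $\bar X'/G\to\bar S$. Let $X'$ be the preimage of $S$, and put $X=X'/G$.

Let $D\subset\bar X'$ be the pullback of the hyperplane at infinity. After shrinking $T$ we may assume the following.
\begin{itemize}
\item The restriction of $D$ to each component of each fibre of $\bar X'\to T_1$ is an effective, big and semiample divisor.
\item The fibres of $X_Z\to Z$ have dimension $<c$. This is possible because $\dim X_Z<d$.
\item Proposition \ref{prop-generic}(2) holds with $V=Z$ for the morphism $X_Z\to Z$, in the finitely many degrees which occur.
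\end{itemize}
Choose $z\in B$. Then (2) follows from \eqref{eq-point}.

By Theorem \ref{thm-fibres}, applied to the square formed by $X_Z,X,Z,S$, the restriction
\[
Q\to\cone(W\sO_Z\to Rf_*W\sO_{X_Z})
\]
is an isogeny. This proves (1). It also shows that $H^i(S,Q)\otimes\Q\to\tilde H^i(X_z)^{<1}$ is surjective. For (3) it remains to prove that the map
\begin{equation}\label{eq-zero}
H^i_{X_Z}(X,W\sO)\to H^i(X_z)^{<1}
\end{equation}
is zero for $i<c$.

Let $Y$ be the fibre of $\bar X'$ over the point of $T_1$ lying above the image of $z$. It is smooth and projective of pure dimension $c$. Let $I\subset\sO_Y$ be the ideal of $D\cap Y$. The closed subset $Y_0=Y\cap X'_Z$ is disjoint from $D$ and contains $(X'_z)_{\rm red}$. Hence the composite of \eqref{eq-zero} with the injection $H^i(X_z)\to H^i(X'_z)$ factors through
\[
H^i_{Y_0}(Y\setminus D,W\sO)=H^i_{Y_0}(Y,WI)\to H^i(Y,WI).
\]
By \cite[Theorem B]{Bau}, if $I$ is the ideal of an effective, big and semiample divisor on a smooth proper variety $Y$, then $H^i(Y,WI)$ is negligible for $i<\dim Y$. This finishes the proof.
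\end{proof}

\subsection{The characterization}

\begin{thm}\label{thm-main}
The following conditions are equivalent.
\begin{enumerate}
\item $S$ has Witt-rational singularities.
\item $S$ has BE-Witt-rational singularities.
\item $S$ satisfies $(\mathrm H_0)$.
\end{enumerate}
\end{thm}

\begin{proof}
(3) $\Rightarrow$ (1). Take $X=X'/G$. By Proposition \ref{prop-local} and Theorem \ref{thm-fibres}, the complex $Q$ is negligible. By \cite[Section 4.1]{CR}, $W\omega_{X,\Q}$ is a direct summand of the direct image of $W\Omega^d_{X',\Q}$. Hence $R^if_*W\omega_{X,\Q}=0$ for $i>0$, by Corollary \ref{cor-dimension} or by \cite[Theorem A]{Bau}. By \cite[Proposition 4.4.6]{CR}, this gives \eqref{intro-eq} for every quasi-resolution.

(1) $\Rightarrow$ (2) is \cite[Proposition 4.4.17]{CR}.

(2) $\Rightarrow$ (3). Suppose that $(\mathrm H_0)$ fails. Condition (2) passes to open subsets, so we may assume that we are in the situation of Proposition \ref{prop-support}. By \cite[Proposition 4.4.3]{CR}, the splitting in (2) exists for every alteration with smooth source. Choosing one which factors through $X$, we see that $Rf_*W\sO_X\otimes\Q\to Q\otimes\Q$ has a section in the derived category of abelian sheaves.

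Cohomology with supports on a noetherian space commutes with $\otimes\,\Q$, and $Q\otimes\Q$ is acyclic outside $Z$. Therefore
\[
H^i_{X_Z}(X,W\sO)\otimes\Q\to H^i_Z(S,Q)\otimes\Q=H^i(S,Q)\otimes\Q
\]
is surjective for all $i$. Parts (2) and (3) of Proposition \ref{prop-support} now contradict each other.
\end{proof}

\subsection{Logarithmic Hodge-Witt sheaves}
In this subsection $f:X\to S$ is projective and birational, $X$ is smooth, $f$ is an isomorphism over $U=S\setminus Z$, and $E=f^{-1}(Z)_{\rm red}=E_1\cup\dots\cup E_\nu$ is a strict normal crossing divisor. The complex $W\Omega^\bullet_X(\log E)$ computes log crystalline cohomology \cite{HK}. In order to apply Theorem \ref{thm-fibres}, we express it through proper schemes without logarithmic structure.

\subsubsection{}
Let $D\subset X$ be a smooth divisor, possibly empty. Let $B$ be the blow-up of $X\times\P^1$ along $D\times\{0\}$, and let $\partial B$ be the strict transform of $X\times\{0,\infty\}$. The function $t+t^{-1}$ on $\P^1$ induces a morphism of pairs
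\[
(B,\partial B)\to(X\times\P^1,X\times\{\infty\}).
\]
We regard it as a square $\sB(D)$ of proper $X$-schemes.

Let $\sB_0$ be this square for $X=\Spec k$. The map $t+t^{-1}$ is bijective on $H^2$. So the only cohomology of $\sB_0$ is $H^1_c(\G_m)=K_0$, of slope $0$. We shift the total complexes of all these squares so that it lies in degree $0$. Consider the cubes
\[
\sB=\sB(E_1)\times_X\dots\times_X\sB(E_\nu),\qquad\sT=\sB_0^\nu.
\]
Blowing down gives a morphism $\sB\to X\times\sT$, which is an isomorphism over $U$. Every vertex of $\sB$ is smooth, and the preimage of $E$ in it has strict normal crossings.

\begin{lemma}\label{lem-conic}
The cone of $\sF_r(S\times\sT)\to\sF_r(\sB)$ is connected by a chain of isogenies to the cone of $W\Omega^{<r}_S\to Rf_*W\Omega^{<r}_X(\log E)$.
\end{lemma}

\begin{proof}
Let $M_0$ and $M$ be the direct images on $X$ of the de Rham-Witt complexes of $X\times\sT$ and of $\sB$. Let $M_0^{\log}$ and $M^{\log}$ be the versions with logarithmic poles along the preimages of $E$. These four complexes form a $\varphi$-equivariant commutative square. The complex $C(\sT)$ is isogenous to $W$. By the K\"unneth formula and \ref{psi}, it therefore suffices to show that the maps
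\[
M\to M^{\log}\leftarrow M_0^{\log}
\]
are isogenies.

This question is local on $X$ and does not involve Frobenius. We may assume that $X$ is \'etale over $\A^d$, and that each $E_i$ is empty or the preimage of a coordinate hyperplane. Then the whole situation lifts to $W$, and our complexes are the completed de Rham complexes of the lifts. It suffices to treat the direct images of each $\Omega^a$ separately. These are coherent, so we only have to check that the maps are quasi-isomorphisms in characteristic zero.

By \'etale base change and the K\"unneth formula we are reduced to $X=\P^1$ and $E=\{0\}$. The cones are then supported at $0$, so we may pass to global Hodge cohomology. The second map is an isomorphism because logarithmic Hodge cohomology does not depend on the compactification. The Hodge cohomology of $M_0^{\log}$ is one-dimensional and comes from $H^0(\partial B,\sO)$.

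For the first map, note that $H^2(B)$ has rank $3$ and surjects onto $H^2(\partial B)$. So $H^n(B,\partial B)$ has rank one for $n=1,2,4$, and is zero otherwise. Pullback from $(\P^1\times\P^1,\P^1\times\{\infty\})$ is bijective in degrees $2$ and $4$. Only the class coming from $H^0(\partial B,\sO)$ remains, as required.
\end{proof}

\begin{lemma}\label{lem-link}
Let $0\le m<\codim Z$, and let $s\in S$ be a closed point. Then $H^0(s)\to H^0(\sB_s)$ is injective, and
\[
H^n(\sB_s)^{<m+1}\cong\bigl(H^{2d-n}_s(S)^{>d-m-1}\bigr)^\vee(-d).
\]
\end{lemma}

\begin{proof}
We use the six operations on rational motives \cite{CD2}. Over $k$ we use the monoidal realization given by rigid cohomology with its Frobenius \cite{CD1,Ve}. For a cube of proper $X$-schemes, let $h(-)$ be the total complex of the direct images of $\Q$ on $X$.

For a smooth divisor $\iota:D\to X$, the blow-up formula gives an exact triangle
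\[
\iota_*\Q(-1)[-2]\to\Q\to h(\sB(D)).
\]
The exceptional divisor of $B$ meets one component of $\partial B$ transversally along $D$, and misses the other. Hence the first arrow is the Gysin map, up to sign. By purity, $h(\sB(D))$ is the direct image of $\Q$ from $X\setminus D$. Taking tensor products, $h(\sB)$ is the direct image of $\Q$ from $X\setminus E$.

The cone of $\Q\to h(\sB)$ is built from shifts of objects $\Q_{E'}(-a)$, with $a\ge1$ and $E'$ a stratum of $E$. Thus $H^*(X_s)\to H^*(\sB_s)$ is bijective in slopes $<1$. This gives the injectivity.

Let $u:U\to S$ and $i_s:s\to S$ be the inclusions, and let $\mathbb D_Y$ denote the dualizing motive of a scheme $Y$. By proper base change, $R\Gamma(\sB_s)$ is the realization of
\[
i_s^*u_*\Q=i_s^*u_*\mathbb D_U(-d)[-2d].
\]
We have the localization triangle $\mathbb D_Z\to\mathbb D_S\to u_*\mathbb D_U$, and $i_s^*\mathbb D_Y$ realizes to $R\Gamma_s(Y)^\vee$. The slopes of $R\Gamma_s(Z)^\vee(-d)$ are at least $d-\dim Z\ge m+1$. The formula follows.
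\end{proof}

\begin{thm}\label{thm-log}
Let $0\le m<\codim Z$. Then $S$ satisfies $(\mathrm H_m)$ if and only if $W\Omega^j_{S,\Q}\to Rf_*W\Omega^j_X(\log E)_\Q$ is an isomorphism for all $j\le m$.
\end{thm}

\begin{proof}
Let $\sX$ be the cube $\sB\to S\times\sT$. By Lemma \ref{lem-conic}, the second condition says that $\sF_r(\sX)$ is negligible for all $r\le m+1$. By Theorem \ref{thm-fibres}, this holds if and only if $H^*(\sX_s)^{<m+1}=0$ for all closed points $s$. By Lemma \ref{lem-link}, that is $(\mathrm H_m)$.
\end{proof}

\begin{remark}\label{rem-sharp}
Let $f$ be the blow-up of a rational point $Z$ on a smooth scheme of dimension $d\ge2$. The residue sequence and Corollary \ref{cor-dimension} give
\[
R^{d-1}f_*W\Omega^d_X(\log E)_\Q\cong H^{d-1}(\P^{d-1},W\Omega^{d-1})_\Q\ne0.
\]
So Theorem \ref{thm-log} fails for $m=\codim Z$.
\end{remark}

\section{Further applications}

In this section $k$ is finite.

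\subsection{Rational points}

\begin{thm}\label{thm-points}
Let $S$ be Cohen-Macaulay, and let $f:X\to S$ be a quasi-resolution. Then $S$ has Witt-rational singularities if and only if $|X_s(\F_q)|\equiv1\bmod q$ for all finite fields $\F_q\supset k$ and all $s\in S(\F_q)$.
\end{thm}

\begin{proof}
Modulo $q$, the integer $|X_s(\F_q)|-1$ is the alternating sum of the traces of the $q$-Frobenius on the spaces $\tilde H^i(X_s)^{<1}$ \cite[Corollary 1.3]{BBE}. Hence the congruences do not depend on $f$, and they follow from $(\mathrm H_0)$.

Conversely, assume the congruences and suppose that $(\mathrm H_0)$ fails. Choose $Z$, $c$ and $z$ as in Proposition \ref{prop-support}. Since $S$ is Cohen-Macaulay, $H^a_Z(S,W_n\sO)=0$ for $a<c$ and all $n$. Hence $H^a_Z(S,W\sO)=0$ for $a<c$. So the map in Proposition \ref{prop-support}(3) is surjective for $i\le c-2$, and $\tilde H^*(X_z)^{<1}$ is concentrated in degree $c-1$.

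Let $q=|k(z)|$, and let $\alpha_1,\dots,\alpha_\mu$ be the eigenvalues of the $q$-Frobenius on this space. We have $\mu\ge1$. The congruences say that $\sum_i(\alpha_i/q)^e$ is $p$-integral for all $e\ge1$. Therefore the rational function $\sum_i(1-\alpha_it/q)^{-1}$ has no pole in the open unit disc. But the slopes are $<1$, so $q/\alpha_1$ is such a pole.
\end{proof}

\subsection{$\Q_\ell$-homology manifolds}

\begin{corollary}\label{cor-ell}
Let $S$ be Cohen-Macaulay and let $\ell\ne p$. Suppose that $R\Gamma_s(S_{\bar k},\Q_\ell)\cong\Q_\ell(-d)[-2d]$ for all $s\in S(\bar k)$. Then $S$ has Witt-rational singularities.
\end{corollary}

\begin{proof}
Let $Y$ be an $\F_q$-scheme of dimension $<d$, and let $\beta$ be an eigenvalue of Frobenius on $H^*(Y_{\bar k},\Q_\ell)$. Then $q^{d-1}/\beta$ is an algebraic integer. For smooth $Y$ this follows by duality from Deligne's integrality theorem \cite[Expos\'e XXI, 5.2.2]{SGA7}, and the general case follows by descent and induction.

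Let $s\in S(\F_q)$. The $\ell$-adic version of \eqref{eq-triangle}, Poincar\'e duality and the trace formula give
\[
|X_s(\F_q)|=1+\sum\pm\,q^d/\beta,
\]
where each $\beta$ is as above. This is congruent to $1$ modulo $q$, so Theorem \ref{thm-points} applies.
\end{proof}

\begin{example}\label{ex-cyclic}
Let $g\in k[x_1,\dots,x_d]$ be non-constant, and let $S_N\subset\A^{d+1}$ be the hypersurface $z^N=g$. The nearby cycles of $g$ are constructible. So only finitely many tame characters of finite order occur in their monodromy. Let $N_0$ be divisible by $p$, by the orders of these characters, and by the multiplicities of the irreducible factors of $g$. We claim that $S_N$ is Witt-rational whenever $N$ is prime to $N_0$.

The scheme $S_N$ is integral and Cohen-Macaulay, and it is smooth where $g\ne0$. Let $u$ be the inclusion of $\{g\ne0\}$ in $\A^d$. The direct image of $\bar\Q_\ell$ under $S_{N,\bar k}\to\A^d_{\bar k}$ is
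\[
\bar\Q_\ell\oplus\bigoplus_{\chi\ne1}u_!g^*\mathcal L_\chi,
\]
where $\chi$ runs through the non-trivial characters of $\mu_N$, and $\mathcal L_\chi$ is the Kummer sheaf. By the choice of $N$ we have $u_!g^*\mathcal L_\chi=Ru_*g^*\mathcal L_\chi$. So these summands have no local cohomology at the points of $\{g=0\}$, and Corollary \ref{cor-ell} applies.

The singular locus of $S_N$ is that of $\{g=0\}$ when $N>1$, and its multiplicities can be arbitrarily large.
\end{example}

\begin{thebibliography}{SGA7}

\bibitem[Bau]{Bau} J.~Baudin, \emph{A Grauert--Riemenschneider vanishing theorem for Witt canonical sheaves}, to appear in Invent. Math., arXiv:2506.14647.

\bibitem[BBP]{BBP} J.~Baudin, F.~Bernasconi and Q.~Posva, \emph{Witt Cohen--Macaulayness of log canonical threefolds}, arXiv:2612.38582.

\bibitem[Ber]{Ber} P.~Berthelot, \emph{Dualit\'e de Poincar\'e et formule de K\"unneth en cohomologie rigide}, C. R. Acad. Sci. Paris \textbf{325} (1997).

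\bibitem[BBE]{BBE} P.~Berthelot, S.~Bloch and H.~Esnault, \emph{On Witt vector cohomology for singular varieties}, Compos. Math. \textbf{143} (2007).

\bibitem[BO]{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[Bh]{Bh} B.~Bhatt, \emph{$p$-adic derived de Rham cohomology}, arXiv:1204.6560.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).

\bibitem[BE]{BE} M.~Blickle and H.~Esnault, \emph{Rational singularities and rational points}, Pure Appl. Math. Q. \textbf{4} (2008).

\bibitem[CR]{CR} A.~Chatzistamatiou and K.~R\"ulling, \emph{Hodge-Witt cohomology and Witt-rational singularities}, Doc. Math. \textbf{17} (2012), arXiv:1104.2145.

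\bibitem[CD1]{CD1} D.-C.~Cisinski and F.~D\'eglise, \emph{Mixed Weil cohomologies}, Adv. Math. \textbf{230} (2012).

\bibitem[CD2]{CD2} D.-C.~Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[De]{De} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem[SGA7]{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem[DOR]{DOR} B.~Dirks, S.~Olano and D.~Raychaudhury, \emph{A Hodge theoretic generalization of $\Q$-homology manifolds}, preprint, 2025.

\bibitem[EM]{EM} V.~Ertl and L.~E.~Miller, \emph{Witt differentials in the h-topology}, J. Pure Appl. Algebra \textbf{223} (2019).

\bibitem[FL]{FL} R.~Friedman and R.~Laza, \emph{Higher Du Bois and higher rational singularities}, Duke Math. J. \textbf{173} (2024).

\bibitem[GNT]{GNT} Y.~Gongyo, Y.~Nakamura and H.~Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. \textbf{21} (2019).

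\bibitem[HW]{HW} C.~Hacon and J.~Witaszek, \emph{On the relative minimal model program for threefolds in low characteristics}, Peking Math. J. \textbf{5} (2022).

\bibitem[HK]{HK} O.~Hyodo and K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque \textbf{223} (1994).

\bibitem[Il]{Il} L.~Illusie, \emph{Complexe de de Rham-Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).

\bibitem[IR]{IR} L.~Illusie and M.~Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham-Witt}, Publ. Math. IH\'ES \textbf{57} (1983).

\bibitem[Ka]{Ka} N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem[Ke]{Ke} K.~Kedlaya, \emph{Fourier transforms and $p$-adic `Weil II'}, Compos. Math. \textbf{142} (2006).

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Quotient spaces modulo algebraic groups}, Ann. of Math. \textbf{145} (1997).

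\bibitem[Kov]{Kov} S.~Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000).

\bibitem[Na]{Na} Y.~Nakkajima, \emph{Weight filtration and slope filtration on the rigid cohomology of a variety in characteristic $p>0$}, M\'em. Soc. Math. Fr. \textbf{130--131} (2012).

\bibitem[PP]{PP} S.~G.~Park and M.~Popa, \emph{Hodge symmetry and Lefschetz theorems for singular varieties}, preprint, 2024.

\bibitem[Ts]{Ts} N.~Tsuzuki, \emph{Cohomological descent of rigid cohomology for proper coverings}, Invent. Math. \textbf{151} (2003).

\bibitem[Ve]{Ve} A.~Vezzani, \emph{The Monsky-Washnitzer and the overconvergent realizations}, Int. Math. Res. Not. (2018).

\end{thebibliography}

\end{document}
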